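\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Sp}{\mathbb S^{2n+1}}
\newcommand{\Lap}{\Delta_{\mathbb H}}
\newcommand{\grad}{\nabla_{\mathbb H}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\al}{\alpha}
\newcommand{\ab}{{\bar\alpha}}
\newcommand{\bb}{{\bar\beta}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\re}{Re}
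\DeclareMathOperator{\im}{Im}

\title[CR Yamabe-type equations]{CR Yamabe-type Equations with General Nonlinearity:\\ Liouville Theorem and Universal Harnack Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every positive solution of $-\Lap u=f(u)$ on the Heisenberg group $\Hn$ is a constant or a Jerison--Lee bubble, provided only that $f(s)/s^{(Q+2)/(Q-2)}$ is nonincreasing. This is the CR form of the Euclidean theorem of Bianchi and Li--Zhang. For $f\ge0$ we also prove a $\sup\times\inf$ Harnack inequality and a local $L^{Q/2}$ bound for $f(u)/u$, with constants that depend on $n$ alone. The proofs rest on a new divergence identity of Jerison--Lee type and a blow-up analysis that is uniform in $f$.
\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}

The CR Nirenberg problem asks which functions on the sphere $\Sp$ are Webster scalar curvatures of contact forms conformal to the standard form $\theta_0$. Up to a constant factor, it is the equation
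\begin{equation}\label{nir}
L_{\theta_0}v=R\,v^{p},\qquad v>0,\qquad p=\frac{Q+2}{Q-2}=1+\frac2n,
\end{equation}
where $Q=2n+2$ and $L_{\theta_0}$ is the conformal sub-Laplacian. Qiang, Tang and Wang \cite{QTW} recently proved energy bounds and compactness for \eqref{nir} under flatness conditions on $R$. Such estimates depend on knowing all possible blow-up profiles. For \eqref{nir} and its approximations, these are positive entire solutions of equations
\begin{equation}\label{main}
-\Lap u=f(u)
\end{equation}
on the Heisenberg group $\Hn$.

The analysis in \cite{QTW} starts from two theorems about pure powers. Ma and Ou \cite{MO} showed that there is no positive entire solution for $f(s)=s^\gamma$ with $1<\gamma<p$. For $f(s)=s^p$, Jerison and Lee \cite{JL} classified the solutions of finite energy. The energy assumption was removed by Catino, Li, Monticelli and Roncoroni \cite{CLMR} for $n=1$. For $n\ge2$ it was removed by J.~Li \cite{Li} and by Li, Liu and Ma \cite{LLM}, after partial results in \cite{CLMR,FV}.

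In Euclidean space, the corresponding theorems \cite{GS,CGS} are cases of a single statement, due to Bianchi \cite{Bi} and in its general form to Y.Y.~Li and L.~Zhang \cite{LZ}. Its structural hypothesis, written with our exponent, is
\begin{equation}\label{M}
s\longmapsto s^{-p}f(s)\quad\text{is nonincreasing on }(0,\infty).\tag{M}
\end{equation}
The paper \cite{LZ} also extends Schoen's Harnack inequality to a class of such nonlinearities. The Euclidean proofs use moving planes or moving spheres. These methods do not carry over to $\Hn$, where the natural reflections and inversions do not fix a hypersurface pointwise. In this paper we prove both the Liouville theorem and the Harnack inequality on $\Hn$ under \eqref{M}.

To state the results, write $\xi=(z,t)\in\mathbb C^n\times\mathbb R$, $z=x+\ii y$, with the group law $(z,t)\circ(z',t')=(z+z',t+t'+2\im z\cdot\bar z')$. Let
\[
X_j=\partial_{x_j}+2y_j\partial_t,\quad Y_j=\partial_{y_j}-2x_j\partial_t,\quad T=\partial_t,\quad \Lap=\frac14\sum_{j=1}^n(X_j^2+Y_j^2).
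\]
The dilations are $\delta_\lambda(z,t)=(\lambda z,\lambda^2t)$. Balls $B_r(\xi)$ refer to the metric $d(\xi,\eta)=|\eta^{-1}\circ\xi|$, where $|\xi|=(|z|^4+t^2)^{1/4}$. The function
\[
\Lambda(z,t)=\big((1+|z|^2)^2+t^2\big)^{-n/2}
\]
solves $-\Lap\Lambda=n^2\Lambda^p$. A \emph{bubble} is a function $a\Lambda(\delta_\lambda(\eta^{-1}\circ\xi))$ with $a,\lambda>0$ and $\eta\in\Hn$. By a \emph{solution} we always mean a positive continuous function that satisfies the equation in the sense of distributions.

\begin{thm}\label{thm:L}
Let $n\ge1$ and let $f:(0,\infty)\to\mathbb R$ satisfy \eqref{M}. If $u$ is a solution of \eqref{main} on $\Hn$, then one of the following holds.
\begin{enumerate}[\rm(i)]
\item $u$ is a constant and $f(u)=0$.
\item $u(\xi)=a\Lambda(\delta_\lambda(\eta^{-1}\circ\xi))$ is a bubble, and $f(s)=n^2\lambda^2a^{-2/n}s^p$ for $0<s<a$.
\end{enumerate}
\end{thm}

Our second theorem is local, and its constant does not depend on the nonlinearity.

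\begin{thm}\label{thm:H}
Let $n\ge1$, let $f\ge0$ satisfy \eqref{M}, and let $u$ be a solution of \eqref{main} in $B_{3r}(\xi_0)$. Then
\begin{equation}\label{harnack}
\sup_{B_r(\xi_0)}\frac{f(u)^n}{u^{n+1}}\cdot\inf_{B_{2r}(\xi_0)}u\le C\,r^{2-Q}
\end{equation}
and
\begin{equation}\label{energy}
\int_{B_r(\xi_0)}\Big(\frac{f(u)}u\Big)^{Q/2}\dd\xi\le C,
\end{equation}
where $C$ depends only on $n$.
\end{thm}

\begin{rem}
\begin{enumerate}[(1)]
\item In Theorem \ref{thm:L}, $f$ may be discontinuous, singular at $0$, or of variable sign. Nothing is assumed about $u$ at infinity. Examples are $s^p+s^\gamma$ with any real $\gamma<p$, $s^p/\log(e+s)$, $\min\{s^p,1\}$ and $s-s^3$.
\item For $f(s)=s^p$, Theorem \ref{thm:H} gives Schoen's inequality $\sup_{B_r}u\cdot\inf_{B_{2r}}u\le Cr^{2-Q}$ and the energy bound $\int_{B_r}u^{p+1}\le C$.
\item The only classification result that we quote is the finite-energy theorem of \cite{JL}. The pure power theorems above are therefore consequences of our argument.
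\end{enumerate}
\end{rem}

Theorem \ref{thm:L} determines the first blow-up profile for very general approximations of \eqref{nir}. For $P\in\Sp$, let $\mathcal C_P:\Hn\to\Sp\setminus\{-P\}$ be the Cayley chart of \cite{QTW}. It satisfies $\mathcal C_P(0)=P$ and
\begin{equation}\label{cayley}
-\Lap(H\cdot v\circ\mathcal C_P)=H^p\,(L_{\theta_0}v)\circ\mathcal C_P,\qquad H=\Lambda\circ\delta_{1/2}.
\end{equation}

\begin{cor}\label{cor}
Let $R$ be positive and continuous on $\Sp$, and let $f_k$ be positive nondecreasing functions satisfying \eqref{M}. Let $v_k$ solve $L_{\theta_0}v_k=Rf_k(v_k)$, put $M_k=\max v_k=v_k(P_k)$, and suppose that $f_k(M_k)/M_k\to\infty$. Then, with $r_k^2=n^2M_k/(R(P_k)f_k(M_k))$,
\[
M_k^{-1}v_k\circ\mathcal C_{P_k}\circ\delta_{r_k}\to\Lambda\ \text{ locally uniformly},\qquad \frac{f_k(M_ks)}{f_k(M_k)}\to s^p\ \text{ for }0<s\le1 .
\]
In particular, let $f$ be positive and nondecreasing, satisfy \eqref{M}, and have $f(s)/s\to\infty$ as $s\to\infty$. If $\limsup_{s\to\infty}f(\lambda s)/f(s)<\lambda^p$ for some $\lambda>1$, then the solutions of $L_{\theta_0}v=Rf(v)$ are uniformly bounded.
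\end{cor}

The last assertion requires no flatness of $R$, and $f$ need not be asymptotic to a power. It does not apply to \eqref{nir} itself, for which conditions on $R$ are necessary.

Some general nonlinearities have been treated before. Zhao \cite{Zhao} extended the method of \cite{MO} to classes of subcritical nonlinearities on Sasakian manifolds. Moving planes were applied to cylindrically symmetric solutions in \cite{BP,ZKR}. For the Euclidean $p$-Laplacian, Y.R.-Y.~Zhang \cite{Zh} proved classification and Harnack theorems for critical equations with monotone coefficients. We know of no earlier result on $\Hn$ that covers the class \eqref{M}.

There are two difficulties. The first is algebraic. Write $f(s)=n^2K(s)s^p$. The vector field in the Jerison--Lee identity contains the curvature $K(u)$. When $K$ is not constant, its divergence contains $K'(u)$ multiplied by second derivatives of $u$, and under \eqref{M} the derivative $K'$ can be a singular measure. In this vector field we replace $K(u)$ by a weighted mean of $K$ over $(0,u)$. The difference between the two is a multiple of the Pohozaev density $(p+1)\int_0^uf-uf(u)$. We then add a term that is quadratic in this difference. The resulting identity, Proposition \ref{prop:id}, has a coercive right-hand side for every $n$ and every nonincreasing $K\ge0$. It controls a measure $\nu$ that vanishes only for constants and bubbles. See \cite{MO,MOW} for the identities attached to powers.

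The second difficulty is to control the cutoff error in this identity without any bound on $u$. We attach to each point the first radius at which an inequality of the form \eqref{harnack} fails. Below these radii $f$ grows at most like $s^{Q/(Q-2)}$, and Section \ref{sec:blow} shows that a blow-up sequence can then converge only to a single fundamental solution. As a result, every failure of the Harnack inequality produces a definite amount of $\nu$. We take a cutoff that is constant near the concentration points and charge its error to these amounts, which gives a local estimate for $\nu$. Both theorems follow from this estimate. The quantization of the Jerison--Lee defect appears, for $f(s)=s^p$, in \cite{Li}. The use of the Pohozaev identity at a pole goes back to Schoen, and Lemma \ref{lem:pole} is close in spirit to an argument of Xu and Yang \cite{XY} for the same equation.

Section \ref{sec:pre} contains the preliminaries, and Section \ref{sec:id} the divergence identity. Section \ref{sec:blow} studies blow-up sequences, and Section \ref{sec:est} proves the estimate for $\nu$. The main results are deduced in Section \ref{sec:proofs}.

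\medskip
\noindent\textbf{Notation.}
\begin{itemize}
\item $Q^*=p+1=2+2/n$, $B_r=B_r(0)$, and $\grad=\frac12(X_1,\dots,X_n,Y_1,\dots,Y_n)$.
\item $\Gamma(\xi)=c_n|\xi|^{-2n}$ is the fundamental solution of $-\Lap$, and $\Gamma_\eta(\xi)=\Gamma(\eta^{-1}\circ\xi)$.
\item $m(\xi,r)=\min_{\overline B_r(\xi)}u$. For a sequence $u_k$ we write $m_k$, and similarly for other quantities.
\item $W^{2,\gamma}_{\mathbb H}$ is the space of functions whose horizontal derivatives of order at most two lie in $L^\gamma$.
\item The positive constants $c,C$ may change from line to line. They depend only on $n$, except in arguments about sequences, where they are only independent of $k$.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{Solutions and scaling}
Until Section \ref{sec:proofs} we assume $f\ge0$. We write $u\in\cS(\Omega)$ if $u$ solves \eqref{main} in $\Omega$ with
\[
f(s)=n^2K(s)s^p,\qquad K:(0,\infty)\to[0,\infty)\ \text{ nonincreasing}.
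\]
The function $K$ is regarded as part of the data. On a set where $u\ge m_0>0$, the equation is unchanged if $K(s)$ is replaced by the bounded function $K(\max\{s,m_0\})$. We call this \emph{truncation at the level $m_0$}.

Let $\cW(\Omega)$ be the set of positive continuous functions that belong to $W^{2,\gamma}_{\mathbb H,loc}(\Omega)$ for all $\gamma<\infty$. Their horizontal gradients are continuous, and $\cS(\Omega)\subset\cW(\Omega)$ by the estimates of \cite{F}. The horizontal gradient of a Sobolev function vanishes almost everywhere on each of its level sets. Applying this twice, we find that
\begin{equation}\label{level}
\Lap u=0\quad\text{a.e. on each level set of }u\in\cW(\Omega).
\end{equation}

For $u\in\cS(\Omega)$ we set
\[
V=\frac{f(u)}u,\qquad \Phi=\frac{V^n}u=(n^2K(u))^nu,\qquad \Theta(\xi,r)=\Phi(\xi)\,m(\xi,r)\,r^{2n}.
\]
The rescaled function $\tilde u=\mu^{-1}u(\xi_0\circ\delta_r\,\cdot)$ again belongs to $\cS$, with
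\begin{equation}\label{scale}
\tilde K(s)=r^2\mu^{2/n}K(\mu s),\qquad \tilde V=r^2V,\qquad \tilde\Phi=r^{2n}\mu\,\Phi .
\end{equation}
Thus $\Theta$ is scale invariant. Every closed ball of radius $r$ contains two points at distance $2r$, and hence a point at distance at least $r$ from any given point. Since $\Lambda\le\min\{1,|\xi|^{-2n}\}$ and $\Lambda\sim|\xi|^{-2n}$ at infinity, every bubble (with its constant $K$) satisfies
\begin{equation}\label{bubble}
\Theta\le n^{2n},\qquad \max\Phi\cdot\int_{\Hn}f(u)=\frac{n^{2n}}{c_n}.
\end{equation}

We use the following form of the Harnack inequality \cite{CGL} and of the interior estimates \cite{F}. If $u>0$ solves $-\Lap u=Vu$ in $B_{2r}(\xi)$ and $|V|\le C_0r^{-2}$ there, then
\begin{equation}\label{reg}
\sup_{B_r(\xi)}(u+r|\grad u|)\le C\,m(\xi,r),\qquad \int_{B_r(\xi)}|Tu|^2\le C\,m(\xi,r)^2r^{Q-4},
\end{equation}
with $C=C(n,C_0)$, together with the corresponding $W^{2,\gamma}_{\mathbb H}$ bounds.

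We also need the doubling lemma of \cite{PQS}.

\begin{lem}\label{lem:doub}
Let $L>0$, and let $r$ be a function with a positive lower bound on $B_{3Lr(\eta)}(\eta)$. Then there is $\eta'$ such that $r(\eta')\le r(\eta)$, $d(\eta,\eta')\le2Lr(\eta)$, and $r\ge r(\eta')/2$ on $B_{Lr(\eta')}(\eta')$.
\end{lem}

\begin{proof}
Start from $\eta$. As long as the last property fails, move to a point of the ball where $r$ is less than half its current value. This stops after finitely many steps, whose total length is at most $2Lr(\eta)$.
\end{proof}

\subsection{Superharmonic functions}
We use the minimum principle, the Riesz representation and the Liouville theorem for positive harmonic functions; see \cite{BLU}. The mean of $\Gamma_\eta$ over $B_r$ is at most $C\min\{\Gamma(\eta),r^{-2n}\}$. The Riesz representation and dominated convergence therefore give two facts about a superharmonic function $h$ with Riesz measure $\mu=-\Lap h$. As $r\to0$,
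\begin{equation}\label{lebesgue}
\frac{\int_{B_r}h}{\int_{B_r}\Gamma}\to\mu(\{0\}),\qquad\text{and}\qquad r^{-Q}\int_{B_r}|h-h(0)|\to0\ \text{ if }h(0)<\infty.
\end{equation}

\begin{lem}\label{lem:super}
Let $u$ be positive and superharmonic in $\Omega$.
\begin{enumerate}[\rm(a)]
\item If $r\le r'$ and $B_{2r'}(\xi)\subset\Omega$, then $m(\xi,r)r^{2n}\le2\,m(\xi,r')r'^{2n}$.
\item If $B_{8r}(\xi)\subset\Omega$ and $m=m(\xi,r)$, then for all $s>0$
\[
\int_{B_r(\xi)}u\le Cmr^Q,\quad \int_{B_r(\xi)}(-\Lap u)\le Cmr^{2n},\quad |\{u>s\}\cap B_r(\xi)|\le Cr^Q\Big(\frac ms\Big)^{1+\frac1n}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (a), compare $u$ on an annulus with $m(\xi,r)r^{2n}\big(d(\cdot,\xi)^{-2n}-(2r')^{-2n}\big)$. The first bound in (b) is the weak Harnack inequality \cite{CDG}, and it also holds on $B_{4r}(\xi)$. Testing with a cutoff gives the second bound on $B_{2r}(\xi)$. In that ball $u$ is the potential of its Riesz measure plus a harmonic function, and the latter is bounded by $Cm$ on $B_r(\xi)$. The third bound follows because $\Gamma$ lies in weak $L^{1+1/n}$.
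\end{proof}

We shall often use (a) to compare the minima of $u$ on nearby balls of comparable radii.

\begin{lem}\label{lem:min}
If $u\in\cS(B_{4r}(\xi))$ and $m=m(\xi,r)$, then $K(m)m^{2/n}r^2\le C$.
\end{lem}

\begin{proof}
Take $\eta\in\overline B_r(\xi)$ with $u(\eta)=m$. If $\eta$ is a local minimum of $u$, then $u$ is constant near $\eta$ and $K(m)=0$. Otherwise there is $\eta'\in B_{r/2}(\eta)$ with $u(\eta')<m$.

By Lemma \ref{lem:super}(a), $u\ge cm$ on $B_{2r}(\xi)$. Hence $-\Lap u\ge cK(m)m^p$ on $O=\{u<m\}\cap B_{r/2}(\eta')$. Since $\Lap|\cdot|^2$ is bounded, the function $w=u+c'K(m)m^pd(\cdot,\eta')^2$ is superharmonic in $O$ for some $c'=c'(n)>0$. As $w(\eta')<m$, there is a point of $\partial O$ where $w<m$. This point lies on $\partial B_{r/2}(\eta')$, so $c'K(m)m^pr^2/4<m$.
\end{proof}

\subsection{The Pohozaev identity}
For bounded $K$ put $F(s)=\int_0^sf$ and
\[
\cP(s)=Q^*F(s)-sf(s)=n^2Q^*\int_0^s\big(K(s')-K(s)\big)s'^p\dd s' .
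\]
The function $\cP$ is nonnegative and nondecreasing, and
\begin{equation}\label{P}
(s^{-Q^*}F)'=-s^{-Q^*-1}\cP\ \text{ a.e.},\qquad \cP(s)\ge n^2s_0^{Q^*}\big(K(s_0)-K(s)\big)\ \text{ for }s\ge s_0 .
\end{equation}
Let $\Xi=\sum_j(x_j\partial_{x_j}+y_j\partial_{y_j})+2tT$ be the generator of the dilations. For $\zeta\in C_c^\infty$ define the quadratic form
\[
\cB_\zeta(u)=\int\frac12|\grad u|^2\,\Xi\zeta-(\Xi u+nu)\,\grad u\cdot\grad\zeta .
\]
For smooth $u$, integration by parts gives $\int\zeta(\Xi u+nu)\Lap u=\cB_\zeta(u)$. By density this holds in $W^{2,2}_{\mathbb H,loc}$. For $u\in\cS(\Omega)$ and $\zeta\in C^\infty_c(\Omega)$ we obtain
\begin{equation}\label{poho}
n\int\zeta\,\cP(u)+\int F(u)\,\Xi\zeta=\cB_\zeta(u).
\end{equation}

\section{A divergence identity}\label{sec:id}

\subsection{The Jerison--Lee tensors}
Let $Z_\al=\frac12(X_\al-\ii Y_\al)$ and let $Z_\ab$ be its conjugate. We write $h_\al=Z_\al h$ and $h_{\al\bb}=Z_\bb Z_\al h$, and we sum over repeated indices. The commutation rules are
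\[
h_{\al\beta}=h_{\beta\al},\qquad h_{\al\bb}-h_{\bb\al}=2\ii\delta_{\al\beta}Th,
\]
and $h_{\al\ab}=\Lap h+\ii nTh$. For $u\in\cW(\Omega)$ define
\[
\ph=u^{-2/n},\quad q=\frac{\ph_\al\ph_\ab}{2\ph},\quad \tau=T\ph,\quad \kappa=\frac{-\Lap u}{n^2u^p},\quad g=q+2\kappa+\ii\tau .
\]
Then $\Lap\ph=(n+2)q+2n\kappa$, that is, $\ph_{\al\ab}=2q+ng$. Following \cite{JL}, set
\begin{gather*}
D_{\al\beta}=\ph_{\al\beta},\qquad E_{\al\bb}=\ph_{\al\bb}-\frac{\ph_\al\ph_\bb}\ph-g\delta_{\al\beta}=\ph_{\bb\al}-\frac{\ph_\al\ph_\bb}\ph-\bar g\delta_{\al\beta},\\
A_\al=\frac{D_{\al\beta}\ph_\bb}\ph,\qquad B_\al=\frac{E_{\al\bb}\ph_\beta}\ph,\qquad G_\al=\ii\tau_\al+\frac{\bar g\ph_\al}{2\ph},\qquad S=A+B,\quad N=A-B .
\end{gather*}
The matrix $E$ is Hermitian and trace-free. At this stage $G$ is only a distribution. The definitions give
\begin{equation}\label{first}
\begin{gathered}
q_\al=\tfrac12S_\al+\frac{\bar g\ph_\al}{2\ph},\qquad g_\al=\tfrac12S_\al+G_\al+2\kappa_\al,\\
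\bar g_\al=\tfrac12S_\al-G_\al+2\kappa_\al+\frac{\bar g\ph_\al}\ph ,
\end{gathered}
\end{equation}
where $\bar g_\al=Z_\al\bar g$. Commuting derivatives, we get
\[
Z_\bb D_{\al\beta}=(2q+ng)_\al+2\ii\tau_\al,\qquad Z_\beta E_{\al\bb}=(2q+n\bar g)_\al-A_\al-\frac{n\bar g\ph_\al}\ph-\bar g_\al .
\]
By \eqref{first} these become, in the sense of distributions,
\begin{equation}\label{bianchi}
\begin{aligned}
Z_\bb D_{\al\beta}&=(n+2)(\tfrac12S_\al+G_\al)+2n\kappa_\al,\\
Z_\beta E_{\al\bb}&=B_\al+(n-1)(\tfrac12S_\al-G_\al+2\kappa_\al).
\end{aligned}
\end{equation}
When $G\in L^2_{loc}$, we define the \emph{defect} of $u$ by
\[
\cD=\ph^{-n-1}\Big(\frac q\ph\big(|D|^2+|E|^2\big)+|G|^2\Big),\qquad \dd\nu=\cD\dd\xi .
\]
Under the rescaling \eqref{scale}, $\nu$ is multiplied by $r^{4-2n}\mu^{2/n-2}$.

\begin{lem}\label{lem:rigid}
If $u\in\cW(\Hn)$ is superharmonic and $\cD=0$ a.e., then $u$ is a constant or a bubble.
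\end{lem}

\begin{proof}
Almost everywhere on $\{q=0\}$ the second horizontal derivatives of $\ph$ vanish, and so do $g$, $D$ and $E$. Hence $D$, $E$ and $G$ vanish a.e. on $\Hn$. By \eqref{bianchi}, $\kappa$ is a nonnegative constant, and so $u$ is smooth. If $\kappa=0$, then $u$ is constant.

Let $\kappa>0$, so that $g\ne0$. By \eqref{first}, $g_\al=0$ and $\bar g_\al=\bar g\ph_\al/\ph$. Thus $\ph=c|g|^2$ for a constant $c>0$. Moreover $Z_\beta(\ph_\al/g)=0$ and $Z_\bb(\ph_\al/g)=\delta_{\al\beta}$. After a left translation we therefore have $\ph_\al=g\bar z_\al$. Then $Z_\al\bar g=\bar z_\al/c$ and $Z_\ab\bar g=0$, so $2c\bar g-(|z|^2-\ii t)$ is constant. Its real part is $4c\kappa$, because $q=0$ at $z=0$. Hence $4c\ph=(|z|^2+4c\kappa)^2+(t-t_0)^2$ for some $t_0$.
\end{proof}

\subsection{The identity}
Let $u\in\cS(\Omega)$ with $K$ bounded, so that $\kappa=K(u)$. We introduce
\[
\rho=Q^*u^{-Q^*}\int_0^uK(s)s^p\dd s,\qquad \omega=\rho-\kappa=\frac{\cP(u)}{n^2u^{Q^*}},\qquad P_\al=\frac{\omega\ph_\al}\ph,\qquad \sigma=q+2\rho .
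\]
Note that $0\le\omega\le\rho$. We regard $\kappa,\rho,\omega$ as functions of $\ph$, and a prime denotes $\mathrm d/\mathrm d\ph$. Then $\kappa$ is nondecreasing and
\begin{equation}\label{rho}
\ph\rho'=(n+1)\omega,\qquad\text{so that}\qquad \rho_\al=(n+1)P_\al .
\end{equation}
Our vector field is
\[
W_\al=\sigma S_\al+2\ii\tau(N_\al-3G_\al)+(4n-2)\,\omega P_\al .
\]
For constant $K$ it reduces to the field of \cite{JL}. We write
\[
\Div U=\ph^{n+1}Z_\ab(\ph^{-n-1}U_\al),\qquad (U,U')=\re U_\al\overline{U'_\al},\qquad \langle U\rangle=U_\al\ph_\ab .
\]

\begin{prop}\label{prop:id}
If $K$ is smooth and bounded, then
\begin{equation}\label{identity}
\begin{aligned}
\re\Div W={}&\frac\sigma\ph\big(|D|^2+|E|^2\big)+\tfrac12|S|^2-2(G,N)+6|G|^2\\
&+2\big(P,\,3G-N+(n+\tfrac12)S\big)+(2n-1)(3n+2)|P|^2\\
&+4n(2n-1)\frac{\kappa\omega^2}\ph+\kappa'\big((8n-4)\,q(q+2\kappa)+12n\tau^2\big).
\end{aligned}
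\end{equation}
Consequently
\begin{equation}\label{coercive}
\re\Div W\ge c\Big(\frac q\ph\big(|D|^2+|E|^2\big)+|G|^2+|P|^2\Big).
\end{equation}
\end{prop}

\begin{proof}
The solution $u$ is smooth. Put $a=\langle A\rangle$, $b=\langle B\rangle\in\mathbb R$, $\gamma=\langle G\rangle$ and $y=\gamma+\frac12(b-a)$. We have $\Div U=Z_\ab U_\al-(n+1)\langle U\rangle/\ph$, $E_{\al\bb}\ph_{\beta\ab}=|E|^2+b$ and $\kappa_\al\ph_\ab=2q\ph\kappa'$. Hence \eqref{bianchi} gives
\begin{equation}\label{divAB}
\begin{aligned}
\ph\Div A&=|D|^2+(n+2)y+4nq\ph\kappa',\\
\ph\Div B&=|E|^2-(n-1)\bar y-b+4(n-1)q\ph\kappa' .
\end{aligned}
\end{equation}
Next,
\[
Z_\ab G_\al=\ii T(2q+ng)+\frac{\overline{g_\al\ph_\ab}+n|g|^2}{2\ph}.
\]
From the definitions, $\ph Tq=\re(\tau_\al\ph_\ab)-q\tau=\im\gamma$. By \eqref{first}, $\im(g_\al\ph_\ab)=\im(\frac12a+\gamma)$. Therefore
\begin{equation}\label{divG}
\ph\im\Div G=\tfrac12\im y+2n\tau\ph\kappa' .
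\end{equation}

By \eqref{first} and \eqref{rho},
\[
\sigma_\ab=\tfrac12\overline{S_\al}+2(n+1)\overline{P_\al}+\frac{g\ph_\ab}{2\ph},\qquad \ii\tau_\ab=-\overline{G_\al}+\frac{g\ph_\ab}{2\ph}.
\]
Let $J=3\re y-b=\re\langle3G-N-\frac12S\rangle$. Combining the last formulas with \eqref{divAB} and \eqref{divG}, we obtain
\begin{align*}
\re\Div(\sigma S)={}&\frac\sigma\ph\big(|D|^2+|E|^2+J\big)+\tfrac12|S|^2+2(n+1)(P,S)+(8n-4)\sigma q\kappa'\\
&+\frac{(q+2\kappa)\re(a+b)-\tau\im a}{2\ph},\\
\re\Div\big(2\ii\tau(N-3G)\big)={}&-2(G,N)+6|G|^2+12n\tau^2\kappa'\\
&+\frac{(q+2\kappa)\re(a-b-3\gamma)-\tau\im(a-3\gamma+3y)}\ph .
\end{align*}
In the sum of the two final fractions, the terms containing $\tau$ cancel, and what remains is $-(q+2\kappa)J/\ph$. Together with $\sigma J/\ph$ this gives $2\omega J/\ph=2(P,3G-N-\frac12S)$.

Finally, $|P|^2=2\omega^2q/\ph$ and $\omega'=(n+1)\omega/\ph-\kappa'$, so
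\[
\re\Div(\omega P)=4\omega\omega'q+\frac{\omega^2}\ph\big(2n\kappa-(n+2)q\big)=\frac{3n+2}2|P|^2+\frac{2n\kappa\omega^2}\ph-4\omega q\kappa' .
\]
Adding the three contributions and using $\sigma-2\omega=q+2\kappa$ proves \eqref{identity}.

We turn to \eqref{coercive}. The last line of \eqref{identity} is nonnegative, and $\sigma\ge q$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\frac q\ph\big(|D|^2+|E|^2\big)\ge\tfrac12\big(|A|^2+|B|^2\big)=\tfrac14\big(|S|^2+|N|^2\big).
\end{equation}
Thus $\re\Div W$ is at least the difference of the two sides of \eqref{CS} plus
\begin{align*}
\mathcal Q={}&\tfrac34\big|S+\tfrac23(2n+1)P\big|^2+\big|\tfrac12N-2G-2P\big|^2+2\big|G-\tfrac12P\big|^2\\
&+\Big((2n-1)(3n+2)-\tfrac13(2n+1)^2-\tfrac92\Big)|P|^2 .
\end{align*}
The last coefficient equals $(28n^2-2n-41)/6$, which is positive for $n\ge2$. For $n=1$ we have $E=0$ and $S=N=A$, and then
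\[
\mathcal Q=\big|A-G+\tfrac12P\big|^2+5\big|G+\tfrac7{10}P\big|^2+\tfrac{23}{10}|P|^2 .
\]
In both cases $\mathcal Q\ge c(|S|^2+|N|^2+|G|^2+|P|^2)$, and \eqref{coercive} follows.
\end{proof}

No derivative of $K$ appears in $W$. This allows us to remove the smoothness assumption.

\begin{prop}\label{prop:cacc}
Let $u\in\cS(\Omega)$ with $K$ bounded. Then $G\in L^2_{loc}(\Omega)$, and for all $\chi\in C_c^\infty(\Omega)$,
\begin{equation}\label{cacc}
\int\chi^2\dd\nu\le C\int|\grad\chi|^2\,e,\qquad e=\ph^{-n-1}(q^2+\rho^2+\tau^2).
\end{equation}
\end{prop}

\begin{proof}
Put $\cD'=\cD+\ph^{-n-1}|P|^2$. By \eqref{CS}, $|\ph^{-n-1}W|^2\le Ce\cD'$. It suffices to prove that $G\in L^2_{loc}$ and that
\begin{equation}\label{weak}
c\int\psi\,\cD'\le-\re\int\ph^{-n-1}W_\al\psi_\ab\qquad\text{for }0\le\psi\in C_c^\infty(\Omega).
\end{equation}
Indeed, \eqref{cacc} then follows by taking $\psi=\chi^2$. For smooth $K$, \eqref{weak} follows from \eqref{coercive}. For general $K$, a partition of unity reduces the claim to a small ball $O\Subset\Omega$.

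Choose smooth nonincreasing functions $K_j$ with $0\le K_j\le K$ and $K_j(s)\to K(s+)$ for all $s$. Let $f_j(s)=n^2K_j(s)s^p$. By \eqref{level}, $K(u)=0$ a.e. on the countably many level sets of $u$ that correspond to jumps of $K$. Hence $f_j(u)\to f(u)$ a.e.

If $O$ is small enough, independently of $j$, Schauder's fixed point theorem gives functions $u_j=u+w_j$ on $\overline O$ with
\[
w_j=\int_O\Gamma_\eta\,\big(f_j(u_j)-f(u)\big)(\eta)\dd\eta,\qquad |w_j|\le\tfrac12\min_{\overline O}u .
\]
They are smooth solutions of $-\Lap u_j=f_j(u_j)$ in $O$. On bounded intervals $f_j'$ is bounded above uniformly in $j$. Therefore
\[
\int_{\Hn}|\grad w_j|^2\le C\int_Ow_j^2+\int_O\big(f_j(u)-f(u)\big)w_j .
\]
For small $O$, the Sobolev inequality absorbs the first term on the right. Thus $w_j\to0$ in $L^2(O)$, and uniformly by equicontinuity.

It follows that $f_j(u_j)\to f(u)$ weakly, and pointwise wherever $K$ is continuous at $u$. On the remaining set $f(u)=0$ a.e. and $f_j(u_j)\ge0$, so the convergence there holds in $L^1$. Hence $f_j(u_j)\to f(u)$ in every $L^\gamma(O)$ with $\gamma<\infty$, and $u_j\to u$ in $W^{2,\gamma}_{\mathbb H,loc}(O)$. All quantities in \eqref{weak} other than $G$ now converge in every $L^\gamma_{loc}$. By \eqref{cacc} for $u_j$, the corresponding fields $G$ are bounded in $L^2_{loc}$, and so they converge weakly. Since $W$ is affine in $G$, \eqref{weak} passes to the limit.
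\end{proof}

By truncation, $\nu$ is a Radon measure for every $u\in\cS(\Omega)$.

\section{Local analysis near blow-up points}\label{sec:blow}

In this section we consider sequences $u_k\in\cS(B_{R_k})$ with $R_k\to\infty$ and arbitrary nonlinearities $f_k$, such that
\begin{equation}\label{seq}
m_k(0,1)=1,\qquad \limsup_{k\to\infty}\,\sup_{B_r}\Phi_k<\infty\quad\text{for every }r>0 .
\end{equation}
The second condition says that locally $f_k(u_k)\le Cu_k^{1+1/n}$. By Lemma \ref{lem:super}, the $u_k$ are locally bounded below by positive constants, and both $u_k$ and $f_k(u_k)$ are bounded in $L^1_{loc}$. After passing to a subsequence, $u_k$ converges in $L^1_{loc}$ to a positive superharmonic function $u$ on $\Hn$, and $f_k(u_k)$ converges weakly to the measure $\mu=-\Lap u$. We call $\eta$ a \emph{blow-up point} if $u_k(\xi_k)\to\infty$ along a subsequence, for some $\xi_k\to\eta$.

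\begin{lem}\label{lem:pole}
If $\eta$ is a blow-up point, then $u=a\Gamma_\eta$ for some $a>0$. There is no other blow-up point, and $u_k\to u$ locally uniformly in $\Hn\setminus\{\eta\}$.
\end{lem}

\begin{proof}
\textbf{Step 1. Blow-up points are isolated.} Apply Lemma \ref{lem:doub} to $u_k^{-1/(2n)}$. Along a subsequence we find $\eta_k\to\eta$ with $M_k=u_k(\eta_k)\to\infty$ and $u_k\le4^nM_k$ on $B_{r_k}(\eta_k)$, where $r_k=M_k^{-1/(2n)}$. On this ball $V_k=(\Phi_ku_k)^{1/n}\le Cr_k^{-2}$. By \eqref{reg} and Lemma \ref{lem:super}(a),
\begin{equation}\label{lower}
u_k\ge c\max\{r_k,d(\cdot,\eta_k)\}^{-2n}\quad\text{in }B_1(\eta_k).
\end{equation}
Thus $u\ge c\Gamma_\eta$ near $\eta$, and $\mu(\{\eta\})\ge c$ by \eqref{lebesgue}. The constant is uniform for $\eta$ in a bounded set, so the blow-up points form a locally finite set. Away from this set $u_k$ and $V_k$ are locally bounded. There, $u_k$ and $\grad u_k$ converge locally uniformly and $Tu_k$ converges weakly in $L^2_{loc}$.

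\smallskip
\textbf{Step 2. Improved growth of the nonlinearity.} After a translation and a renormalization we may assume that $\eta=0$. Fix $r_0<1/4$ such that $\overline B_{4r_0}$ contains no other blow-up point. Passing to a subsequence, we now take
\[
M_k=\max_{\overline B_{r_0}}u_k=u_k(\eta_k)\to\infty,\qquad \eta_k\to0,\qquad r_k=M_k^{-1/(2n)} .
\]
Then \eqref{lower} holds as before, with $c<1$. We compute $F_k$ and $\cP_k$ with $K_k$ truncated at the level $1$, which does not change the equation in $B_1$. Every value in $[1,M_k]$ is attained by $u_k$ in $\overline B_1$. Hence
\begin{equation}\label{serrin}
f_k(s)\le Cs^{1+1/n},\qquad F_k(s)\le Cs^{2+1/n}\qquad(1\le s\le M_k).
\end{equation}
Apply \eqref{poho} with a nonnegative cutoff that equals $1$ on $B_{2r_0}$ and is supported in $B_{3r_0}$. By Step 1,
\begin{equation}\label{Pbound}
\int_{B_{2r_0}}\cP_k(u_k)\le C .
\end{equation}
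Since $\cP_k$ is nondecreasing, \eqref{lower}, \eqref{serrin} and \eqref{Pbound} give
\[
\int_1^{cM_k}\cP_k(s)\,s^{-2-1/n}\dd s\le C .
\]
For $1\le s\le cM_k$, we deduce from \eqref{P} and \eqref{serrin} that
\[
F_k(s)\le CM_k^{-1/n}s^{Q^*}+\Psi_k(s),\qquad \Psi_k(s)=s^{Q^*}\int_s^{cM_k}\cP_k(s')\,s'^{-Q^*-1}\dd s' .
\]
The preceding bound shows that $\Psi_k(s)\le Cs^{1+1/n}$ and, by Fubini's theorem, that $\int_1^{cM_k}\Psi_k(s)s^{-2-1/n}\dd s\le C$. As $sf_k\le Q^*F_k$, we get
\begin{equation}\label{fk}
f_k(s)\le C\big(M_k^{-1/n}s^p+s^{1/n}\big)\qquad(1\le s\le M_k),
\end{equation}
where the range $s\ge cM_k$ is covered by \eqref{serrin}. Along a subsequence, $F_k$ converges locally uniformly on $[1,\infty)$ to a nondecreasing function $F$. By Fatou's lemma,
\begin{equation}\label{F}
F(s)\le Cs^{1+1/n},\qquad \int_1^\infty F(s)\,s^{-2-1/n}\dd s<\infty .
\end{equation}

\smallskip
\textbf{Step 3. The regular part is finite.} Let $a=\mu(\{0\})>0$. By the Riesz representation, $u=a\Gamma+h$ with $h\ge0$ superharmonic on $\Hn$. In $B_{r_0}$ the measure $-\Lap h$ has a density $\psi$, and
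\[
0\le\psi\le Q^*F(u)/u\le Cu^{1/n}.
\]
Since $u\ge1$ there, $\psi/u$ is bounded. We apply \eqref{reg} on balls $B_{|\xi|/4}(\xi)$ and then Lemma \ref{lem:super}(a). This gives $u\le C|\xi|^{-2n}$ near $0$, and hence $\psi\le C|\xi|^{-2}$.

The weak-type bound of Lemma \ref{lem:super}(b) and \eqref{F} imply that $F(u)\in L^1(B_{r_0})$. As $a\Gamma\psi\le u\psi\le Q^*F(u)$, we conclude that $h(0)<\infty$.

Put $h_r=h\circ\delta_r-h(0)$. By \eqref{lebesgue}, $h_r\to0$ in $L^1_{loc}$ as $r\to0$. Also $|\Lap h_r|\le C|\xi|^{-2}$ on each fixed ball when $r$ is small. Thus $h_r\to0$ weakly in $W^{2,2}_{\mathbb H,loc}(\Hn\setminus\{0\})$.

\smallskip
\textbf{Step 4. The regular part vanishes.} Fix $0\le\zeta\in C_c^\infty(B_1)$ with $\zeta=1$ near $0$, and let $\zeta_r=\zeta\circ\delta_{1/r}$ for $r<r_0$. Apply \eqref{poho} to $u_k$, discard $\cP_k\ge0$, and let $k\to\infty$. We obtain
\begin{equation}\label{sign}
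\int F(u)\,\Xi\zeta_r\le\cB_{\zeta_r}(u)=r^{2n}\,\cB_\zeta\big(ar^{-2n}\Gamma+h(0)+h_r\big).
\end{equation}
Since $\Gamma$ is harmonic on the support of $\zeta-\zeta_r$, we have $\cB_\zeta(\Gamma)=\cB_{\zeta_r}(\Gamma)=r^{-2n}\cB_\zeta(\Gamma)$. So $\cB_\zeta(\Gamma)=0$. Expanding the quadratic form, we see that the right side of \eqref{sign} tends to
\[
-nah(0)\int\grad\Gamma\cdot\grad\zeta=-nah(0).
\]
The left side tends to $0$, because $F(u)$ is integrable. Hence $h(0)=0$, and $h\equiv0$ by the strong minimum principle. The remaining assertions follow from Step 1.
\end{proof}

We next show that the mass of the pole comes from a single bubble.

\begin{prop}\label{prop:one}
Suppose that a sequence satisfying \eqref{seq} has a blow-up point. Then along a subsequence $\limsup_k\sup_{B_r}\Phi_k\le n^{2n}$ for every $r>0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:pole}, $u=a\Gamma_\eta$. Some point of $\overline B_1$ has distance at least $1$ from $\eta$, and $m_k(0,1)=1$, so $c_na\ge1$. It therefore suffices to prove
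\begin{equation}\label{goal}
\limsup_k\,\sup_{B_r}\Phi_k\le\frac{n^{2n}}{c_na}\qquad\text{for every }r>0.
\end{equation}
This statement is invariant under translation and renormalization, so we may use the setting of Step 2 above.

First, $K_k(s)\to0$ for each $s>0$; here $K_k$ is not truncated. Indeed, on a fixed ball far from $0$ we have $c\le u_k\le s$ for large $k$, while the integral of $f_k(u_k)$ over this ball tends to $0$.

\smallskip
\textbf{Step 1. The profile at the maximum.} The functions $v_k=M_k^{-1}u_k(\eta_k\circ\delta_{r_k}\cdot)$ belong to $\cS$, with $\tilde K_k(s)=M_k^{1/n}K_k(M_ks)$. On $B_{r_0/(2r_k)}$ we have $v_k\le v_k(0)=1$, and the potentials $\tilde V_k$ are bounded. So a subsequence converges locally uniformly to a positive function $v$. By \eqref{P} and \eqref{Pbound}, for $0<s<1$,
\[
\int_{\{v_k\ge s\}\cap B_{r_0/(2r_k)}}\big(\tilde K_k(s)-\tilde K_k(v_k)\big)\le\frac{C}{s^{Q^*}M_k}\to0 .
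\]
The integrand is nonnegative, and $v_k$ has a uniform positive lower bound on each fixed ball. Along a subsequence, $\tilde K_k(v_k)$ therefore converges in $L^1_{loc}$ to a constant $\kappa_0$, and $\tilde K_k(s)\to\kappa_0$ for every $s\in(0,1)$. Thus $-\Lap v=n^2\kappa_0v^p$.

Lemma \ref{lem:super}(b) gives $|\{v>s\}|\le Cs^{-1-1/n}$. Hence $v\in L^{Q^*}(\Hn)$ and $\kappa_0>0$. By \cite{JL}, a positive solution of this equation in $L^{Q^*}(\Hn)$ is a bubble. In view of \eqref{bubble}, its mass $a_1=\int n^2\kappa_0v^p$ satisfies
\begin{equation}\label{a1}
(n^2\kappa_0)^na_1=n^{2n}/c_n .
\end{equation}

\smallskip
\textbf{Step 2. There is no second peak.} We claim that for each $L>1$ there is $C_L$ such that, for large $k$,
\begin{equation}\label{peak}
\{\xi\in\overline B_{r_0}:u_k(\xi)\ge M_k/L\}\subset B_{C_Lr_k}(\eta_k).
\end{equation}
Otherwise, along a subsequence, this set contains points $\xi_k$ for which $d_k=d(\xi_k,\eta_k)$ satisfies $d_k/r_k\to\infty$. Necessarily $d_k\to0$.

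Consider $w_k=d_k^{2n}u_k(\eta_k\circ\delta_{d_k}\cdot)$. This rescaling preserves $\Phi$. By \eqref{lower} and Lemma \ref{lem:super}(a), $c\le\min_{\overline B_1}w_k\le C$. After division by this minimum, $w_k$ satisfies \eqref{seq}. It has a blow-up point at $0$ and another on $\partial B_1$, which contradicts Lemma \ref{lem:pole}.

\smallskip
\textbf{Step 3. Conclusion.} We have $a=\lim\int_{B_{r_0}}f_k(u_k)$, and we split this integral into three parts. The part where $u_k\le L$ tends to $0$, since $K_k(1)\to0$. By \eqref{fk} and Lemma \ref{lem:super}(b), the part where $L<u_k<M_k/L$ is at most
\[
C\sum_{s}\Big(\Big(\frac s{M_k}\Big)^{1/n}+\frac1s\Big)\le CL^{-1/n},
\]
where $s$ runs over the numbers $2^jL$, $j\ge0$, below $M_k/L$. By \eqref{peak}, the last part has upper limit at most $a_1$. Letting $L\to\infty$ gives $a\le a_1$.

Now fix $r$, and take $L$ so large that $u_k\le L$ on $B_r\setminus B_{r_0}$ for large $k$. We estimate $\Phi_k$ on $B_r$ in the same three ranges. Where $u_k\le L$, it tends to $0$ uniformly. Where $L<u_k<M_k/L$, \eqref{fk} gives $\Phi_k\le C(u_k/M_k+u_k^{-n})\le C/L$. Where $u_k\ge M_k/L$, we have
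\[
\Phi_k\le\big(n^2\tilde K_k(1/L)\big)^n\to(n^2\kappa_0)^n.
\]
Together with \eqref{a1} and $a\le a_1$, this proves \eqref{goal}.
\end{proof}

From now on let $\Theta_*=2n^{2n}$. We record two quantitative consequences.

\begin{lem}\label{lem:diam}
There are $L_0\ge10$ and $C_0$, depending only on $n$, with the following property. If $u\in\cS(B_{2L_0r}(\xi))$ and $\Theta(\cdot,r)\le\Theta_*$ on $B_{L_0r}(\xi)$, then the set $\{V>C_0r^{-2}\}\cap B_{2r}(\xi)$ has diameter at most $r/100$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $u_k$ with $L_0=C_0=k$. Normalize them so that $\xi=0$, $r=1$ and $m_k(0,1)=1$. By Lemma \ref{lem:super}(a), they satisfy \eqref{seq}. By Lemma \ref{lem:pole}, along a subsequence $V_k=(\Phi_ku_k)^{1/n}$ is locally bounded outside at most one point. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:quantum}
There are $L_1\ge10$ and $c_1>0$, depending only on $n$, with the following property. If $u\in\cS(B_{2L_1r}(\xi))$, $\Theta(\cdot,r/4)\le\Theta_*$ on $B_{L_1r}(\xi)$, and $\Theta(\xi,r)\ge\Theta_*$, then $K(u(\xi))>0$ and
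\[
\nu\big(B_{L_1r/2}(\xi)\big)\ge c_1r^{-2}K(u(\xi))^{1-n}.
\]
\end{lem}

\begin{proof}
The positivity of $K(u(\xi))$ is clear, and the inequality is invariant under \eqref{scale}. Suppose that it fails for $u_k$ with $L_1=k$ and $c_1=1/k$. Normalize so that $\xi=0$, $r=1$ and $m_k(0,1)=1$. Then \eqref{seq} holds and $\Phi_k(0)\ge\Theta_*$. By Proposition \ref{prop:one}, there is no blow-up point. So a subsequence converges to some $u\in\cW(\Hn)$, weakly in every $W^{2,\gamma}_{\mathbb H,loc}$ and with locally uniform convergence of $u_k$ and $\grad u_k$.

Since $u_k(0)$ is bounded, $K_k(u_k(0))\ge c$. Hence $\nu_k\to0$ on every ball, and the limit $u$ has $\cD=0$. By Lemma \ref{lem:min}, $m_k(0,r)\le Cr^{-n}$ for each fixed $r$ and large $k$, so $u$ is not constant. By Lemma \ref{lem:rigid}, $u$ is a bubble, say with $-\Lap u=n^2\kappa_0u^p$.

On a closed ball where $u<u(0)$ we have $K_k(u_k)\ge K_k(u_k(0))$ for large $k$. Thus $\limsup K_k(u_k(0))\le\kappa_0$. By \eqref{bubble}, $\limsup\Theta_k(0,1)\le n^{2n}$, which is a contradiction.
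\end{proof}

\section{A priori estimates}\label{sec:est}

Let $u\in\cS(\Omega)$ and $\eps>0$. For $\overline B_\eps(\xi)\subset\Omega$, define
\[
r_*(\xi)=\min\big(\{r\in(0,\eps]:\Theta(\xi,r)\ge\Theta_*\}\cup\{\eps\}\big).
\]
The function $\Theta(\xi,r)$ is continuous in $r$, and it tends to $0$ as $r\to0$, locally uniformly in $\xi$. So $r_*$ is well defined and has a positive lower bound on compact sets. Moreover $\Theta(\xi,r)\le\Theta_*$ for $r\le r_*(\xi)$. Lemmas \ref{lem:doub} and \ref{lem:quantum} give the following statement.

\begin{lem}\label{lem:select}
Suppose that $B_{10L_1\eps}(\eta)\subset\Omega$ and $r_*(\eta)<\eps$. Then there are $\eta'$ and $r'\le r_*(\eta)$ such that $d(\eta,\eta')\le2L_1r_*(\eta)$, $K(u(\eta'))>0$, and
\[
r_*\ge\frac{r'}2\ \text{ on }B_{L_1r'}(\eta'),\qquad \nu\big(B_{L_1r'/2}(\eta')\big)\ge c_1r'^{-2}K(u(\eta'))^{1-n}.
\]
\end{lem}

The next proposition bounds the cutoff error in \eqref{cacc} by a small multiple of the defect and a term of lower order.

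\begin{prop}\label{prop:step}
There is $\eps_0=\eps_0(n)>0$ such that, for $0<\eps<\eps_0$ and $u\in\cS(B_{100r}(\xi_0))$,
\[
\nu(B_r(\xi_0))\le C\eps^2\,\nu(B_{4r}(\xi_0))+C_\eps r^{-2}\big(m(\xi_0,r)r^n\big)^{2-2/n}.
\]
Here $C$ depends only on $n$, and $C_\eps$ only on $n$ and $\eps$.
\end{prop}

\begin{proof}
By scaling we take $\xi_0=0$ and $r=1$. We choose $\eps_0=(1000L_1)^{-1}$. For $\xi\in B_4$ let
\[
\ell(\xi)=\frac1{2L_0}\inf_{\eta\in B_5}\big(r_*(\eta)+d(\xi,\eta)\big),\qquad b(\xi)=\big(m(\xi,\ell(\xi))\,\ell(\xi)^n\big)^{2-2/n}.
\]
The function $\ell$ is $\frac1{20}$-Lipschitz, has a positive lower bound, and satisfies $\ell\le\eps/(2L_0)$. On $B_{L_0\ell(\xi)}(\xi)$ we have $r_*\ge\ell(\xi)$. Thus Lemma \ref{lem:diam} applies with center $\xi$ and radius $\ell(\xi)$.

\smallskip
\textbf{Step 1. The cutoff.} Let $\Sigma=\{\xi\in B_4:V(\xi)\ell(\xi)^2>4C_0\}$. By Lemma \ref{lem:diam}, if $\xi,\eta\in\Sigma$ and $d(\xi,\eta)<2\ell(\xi)$, then $d(\xi,\eta)\le\ell(\xi)/100$.

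Choose a maximal family of points $\xi_j\in\Sigma$ for which the balls $B_{\ell_j/2}(\xi_j)$, $\ell_j=\ell(\xi_j)$, are disjoint. This family is finite. By maximality, each point of $\Sigma$ lies in some $B_{2\ell_j}(\xi_j)$, and hence
\begin{equation}\label{Sigma}
\Sigma\subset\bigcup_j\overline B_{\ell_j/100}(\xi_j).
\end{equation}
Fix $\chi_0\in C_c^\infty(B_2)$ with $\chi_0=1$ on $B_{3/2}$. Take $\theta_j\in C_c^\infty(B_{\ell_j/2}(\xi_j))$ with $\theta_j=1$ on $B_{\ell_j/4}(\xi_j)$ and $|\theta_j|+\ell_j|\grad\theta_j|\le C$. Set
\[
\chi=\chi_0+\sum_j\theta_j\big(\chi_0(\xi_j)-\chi_0\big).
\]
Then $\chi=1$ on $B_1$ and $|\grad\chi|\le C$. The gradient of $\chi$ vanishes outside
\[
\mathcal G=B_{5/2}\setminus\bigcup_jB_{\ell_j/4}(\xi_j).
\]
We truncate $K$ at the level $m_0=m(0,3)$ to define $\rho$, and apply Proposition \ref{prop:cacc} in $B_3$. This gives $\nu(B_1)\le C\int_{\mathcal G}e$.

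\smallskip
\textbf{Step 2. The estimate on $\mathcal G$.} Let $\xi\in\mathcal G$ and $\ell=\ell(\xi)$. By \eqref{Sigma} and the Lipschitz bound for $\ell$, the ball $B_{\ell/10}(\xi)$ does not meet $\Sigma$. So $V\le C\ell^{-2}$ on this ball. By \eqref{reg} and Lemma \ref{lem:super}(a), $u$ is comparable to $m(\xi,\ell)$ on $B_{\ell/20}(\xi)$, and
\[
\int_{B_{\ell/20}(\xi)}\ph^{-n-1}(q^2+\tau^2)\le C\,m(\xi,\ell)^{2-2/n}\ell^{Q-4}=Cb(\xi).
\]

To estimate $\rho$, note that each $s\in[m_0,m(\xi,\ell)]$ equals $m(\xi,r)$ for some $r\in[\ell,6]$. By Lemma \ref{lem:min}, $K(s)s^{2/n}\le C\ell^{-2}$ for such $s$. The truncated $K$ is constant below $m_0$ and nonincreasing. Hence a bound of the same form holds for all $0<s\le Cm(\xi,\ell)$. It follows that $\rho\le C\ph\ell^{-2}$ on $B_{\ell/20}(\xi)$, and so
\[
\int_{B_{\ell/20}(\xi)}e\le Cb(\xi).
\]

By Vitali's lemma, $\mathcal G$ is covered by a family of such balls for which the concentric balls $B_{\ell/100}(\xi)$ are disjoint. On each of the smaller balls, $b$ and $\ell$ are comparable to their values at the center. Therefore
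\begin{equation}\label{sum}
\nu(B_1)\le C\int_{B_3}b\,\ell^{-Q}\dd\xi .
\end{equation}

\smallskip
\textbf{Step 3. Charging the error to the defect.} By Lemma \ref{lem:super}(a), the set where $\ell\ge\eps/(4L_0)$ contributes at most $C_\eps m(0,1)^{2-2/n}$ to \eqref{sum}.

Let $\xi\in B_3$ have $\ell(\xi)<\eps/(4L_0)$. There is $\eta$ with $r_*(\eta)+d(\xi,\eta)\le4L_0\ell(\xi)<\eps$. Take $\eta'$ and $r'$ from Lemma \ref{lem:select}, and let $L_2=16L_0L_1$. Then
\[
B'=B_{L_1r'/2}(\eta')\subset B_{L_2\ell(\xi)}(\xi)\subset B_4 .
\]
Since $r_*\ge r'/2$ on $B_{L_1r'}(\eta')$, we have $\ell\ge r'/(4L_0)$ on $B'$.

We also have $m(\xi,L_2\ell(\xi))\le u(\eta')$. Lemma \ref{lem:min}, for the original nonincreasing $K$, and Lemma \ref{lem:super}(a) now give
\[
m(\xi,\ell(\xi))\,\ell(\xi)^n\le CK(u(\eta'))^{-n/2}.
\]
Consequently
\begin{equation}\label{charge}
b(\xi)\le CK(u(\eta'))^{1-n}\le Cr'^2\nu(B')\le C\int_{B_{L_2\ell(\xi)}(\xi)}\ell^2\dd\nu .
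\end{equation}

We insert \eqref{charge} into \eqref{sum} and use Fubini's theorem. If $d(\xi,\xi')<L_2\ell(\xi)$, then $\ell(\xi')+d(\xi,\xi')\le C\ell(\xi)\le C\eps$. Hence, for each $\xi'\in B_4$,
\[
\ell(\xi')^2\int_{\{\xi\in B_3:\,d(\xi,\xi')<L_2\ell(\xi)\}}\ell(\xi)^{-Q}\dd\xi\le C\ell(\xi')^2\log\frac{C\eps}{\ell(\xi')}\le C\eps^2 .
\]
The remaining part of \eqref{sum} is thus at most $C\eps^2\nu(B_4)$.
\end{proof}

\begin{thm}\label{thm:defect}
If $u\in\cS(B_{400r}(\xi_0))$ and $K(u(\xi_0))>0$, then
\[
\nu(B_r(\xi_0))\le Cr^{-2}K(u(\xi_0))^{1-n}.
\]
\end{thm}

\begin{proof}
We take $\xi_0=0$ and $r=1$, and use the absorption argument of Simon \cite{Si}. The number
\[
I=\sup\big\{r^{2n}\nu(B_r(\xi)):|\xi|+100r\le100\big\}
\]
is finite, because $\nu(B_{100})<\infty$. Cover a ball $B_r(\xi)$ from this supremum by at most $C$ balls $B_{r/8}(\xi_i)$ with $\xi_i\in B_r(\xi)$. Each ball $B_{r/2}(\xi_i)$ is again admissible in the supremum. By Lemma \ref{lem:super}(a),
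\[
m(\xi_i,r/8)\,r^{2n}\le Cm(\xi_i,101)\le Cm(0,1).
\]
Apply Proposition \ref{prop:step} to the balls $B_{r/8}(\xi_i)$, multiply by $r^{2n}$, and sum. Since $r^{2n-2}(mr^n)^{2-2/n}=(mr^{2n})^{2-2/n}$, we obtain
\[
I\le C\eps^2I+C_\eps m(0,1)^{2-2/n}.
\]
For a small $\eps=\eps(n)$ this gives $\nu(B_1)\le I\le Cm(0,1)^{2-2/n}$. Finally $m(0,1)\le CK(u(0))^{-n/2}$, by Lemma \ref{lem:min} and the monotonicity of $K$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:L}]
Write $f(s)=n^2K(s)s^p$. We first reduce to the case $K\ge0$ by a Keller--Osserman barrier. Suppose that $K(s_0)<0$, and put $k_0=n^2|K(s_0)|$. Then $\Lap u\ge k_0u^p$ on $\{u>s_0\}$. On $B_r$, the function
\[
w=Mr^{3n}(r^4-|\xi|^4)^{-n}
\]
satisfies $\Lap w\le CM^{-2/n}w^p$. Choose $M$, independently of $r$, so that $\Lap w\le k_0w^p$. The open set $\{u>s_0+w\}$ is relatively compact in $B_r$, and $u-w$ is subharmonic on it. So this set is empty. Letting $r\to\infty$ gives $u\le s_0$.

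This holds for every $s_0$ with $K(s_0)<0$. Hence $\{K(u)<0\}$ is contained in a single level set of $u$, and it has measure zero by \eqref{level}. Thus $u$ also solves the equation with $\max\{K,0\}$ in place of $K$, and $u\in\cS(\Hn)$.

If $K(u)\le0$ everywhere, then $u$ is harmonic and positive, so (i) holds. Otherwise choose $\xi_0$ with $K(u(\xi_0))>0$, and let $r\to\infty$ in Theorem \ref{thm:defect}. This gives $\nu=0$. By Lemma \ref{lem:rigid}, $u$ is a constant or a bubble.

If $u=a\Lambda(\delta_\lambda(\eta^{-1}\circ\cdot))$, then $K(u)=\lambda^2a^{-2/n}$ a.e. For $0<s<s'<a$ the set $\{s<u<s'\}$ is open and nonempty, so $K(s)\ge\lambda^2a^{-2/n}\ge K(s')$. Therefore $K=\lambda^2a^{-2/n}$ on $(0,a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:H}]
By scaling we take $\xi_0=0$ and $r=1$. Define $r_*$ as in Section \ref{sec:est}, with $\eps<(1000L_1)^{-1}$. Suppose that $r_*(\eta)<\eps$ for some $\eta\in B_{3/2}$. Lemma \ref{lem:select} gives $\eta'\in B_2$ and $r'<\eps$. By Theorem \ref{thm:defect},
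\[
c_1r'^{-2}K(u(\eta'))^{1-n}\le\nu\big(B_{1/400}(\eta')\big)\le CK(u(\eta'))^{1-n}.
\]
This is impossible if $\eps=\eps(n)$ is small enough. For this $\eps$ we conclude that
\begin{equation}\label{final}
\Phi(\eta)\,m(\eta,\eps)\le\Theta_*\eps^{-2n}\qquad\text{for all }\eta\in B_{3/2}.
\end{equation}
Since $\Phi=f(u)^n/u^{n+1}$ and $m(\eta,\eps)\ge\inf_{B_2}u$, this proves \eqref{harnack}.

For \eqref{energy}, note that $V^{Q/2}=V^{n+1}=\Phi f(u)$. Let $\xi\in B_1$. By \eqref{final} and Lemma \ref{lem:super}(a), $\Phi\le C/m(\xi,\eps)$ on $B_\eps(\xi)$. By Lemma \ref{lem:super}(b), $\int_{B_\eps(\xi)}f(u)\le Cm(\xi,\eps)$. Hence $\int_{B_\eps(\xi)}V^{Q/2}\le C$, and $B_1$ is covered by $C$ such balls.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The functions $\hat f_k(s)=f_k(M_ks)/f_k(M_k)$ are nondecreasing, satisfy \eqref{M}, and equal $1$ at $s=1$. They are therefore uniformly Lipschitz on compact subsets of $(0,\infty)$. Along a subsequence they converge locally uniformly to a positive continuous function $\hat f$ that satisfies \eqref{M}.

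By assumption $r_k\to0$, so $H_k=H\circ\delta_{r_k}\to1$ locally uniformly. Put $u_k=M_k^{-1}H_k\cdot v_k\circ\mathcal C_{P_k}\circ\delta_{r_k}$. Then $0<u_k\le u_k(0)=1$, and by \eqref{cayley},
\[
-\Lap u_k=n^2\,\frac{R\circ\mathcal C_{P_k}\circ\delta_{r_k}}{R(P_k)}\,H_k^p\,\hat f_k(u_k/H_k).
\]
The right side is nonnegative and uniformly bounded. A subsequence of $u_k$ thus converges locally uniformly to a superharmonic function $u$ with $0\le u\le u(0)=1$. This function is positive and solves $-\Lap u=n^2\hat f(u)$.

By Theorem \ref{thm:L}, $u=\Lambda\circ\delta_\lambda$ and $\hat f(s)=\lambda^2s^p$ on $(0,1)$. Continuity at $s=1$ gives $\lambda=1$. These limits do not depend on the subsequence, so the first assertion follows.

For the second assertion, suppose that $f_k=f$ and $M_k\to\infty$. The first assertion gives $f(M_k)/f(M_k/\lambda)\to\lambda^p$ for every $\lambda>1$, contrary to the hypothesis.
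\end{proof}

\begin{thebibliography}{99}

\bibitem{Bi} G. Bianchi, \emph{Non-existence of positive solutions to semilinear elliptic equations on $\mathbb R^n$ or $\mathbb R^n_+$ through the method of moving planes}, Comm. Partial Differential Equations 22 (1997).

\bibitem{BP} I. Birindelli and J. Prajapat, \emph{Nonlinear Liouville theorems in the Heisenberg group via the moving plane method}, Comm. Partial Differential Equations 24 (1999).

\bibitem{BLU} A. Bonfiglioli, E. Lanconelli and F. Uguzzoni, \emph{Stratified Lie Groups and Potential Theory for their Sub-Laplacians}, Springer, 2007.

\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).

\bibitem{CDG} L. Capogna, D. Danielli and N. Garofalo, \emph{An embedding theorem and the Harnack inequality for nonlinear subelliptic equations}, Comm. Partial Differential Equations 18 (1993).

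\bibitem{CLMR} G. Catino, Y.Y. Li, D.D. Monticelli and A. Roncoroni, \emph{A Liouville theorem in the Heisenberg group}, arXiv:2310.10469.

\bibitem{CGL} G. Citti, N. Garofalo and E. Lanconelli, \emph{Harnack's inequality for sum of squares of vector fields plus a potential}, Amer. J. Math. 115 (1993).

\bibitem{FV} J. Flynn and J. V\'etois, \emph{Liouville-type results for the CR Yamabe equation in the Heisenberg group}, preprint, 2023.

\bibitem{F} G.B. Folland, \emph{Subelliptic estimates and function spaces on nilpotent Lie groups}, Ark. Mat. 13 (1975).

\bibitem{GS} B. Gidas and J. Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. 34 (1981).

\bibitem{JL} D. Jerison and J.M. Lee, \emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc. 1 (1988).

\bibitem{Li} J. Li, \emph{Classification of positive entire solutions of the CR Yamabe equation on the Heisenberg group}, arXiv:2608.10642.

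\bibitem{LLM} J.-H. Li, Y.-L. Liu and X.-N. Ma, preprint, 2026.

\bibitem{LZ} Y.Y. Li and L. Zhang, \emph{Liouville-type theorems and Harnack-type inequalities for semilinear elliptic equations}, J. Anal. Math. 90 (2003).

\bibitem{MO} X.-N. Ma and Q. Ou, \emph{A Liouville theorem for a class semilinear elliptic equations on the Heisenberg group}, Adv. Math. 413 (2023).

\bibitem{MOW} X.-N. Ma, Q. Ou and T. Wu, \emph{Jerison--Lee identity and semi-linear subelliptic equation on CR manifold}, arXiv:2311.16428.

\bibitem{PQS} P. Pol\'a\v cik, P. Quittner and P. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. 139 (2007).

\bibitem{QTW} J. Qiang, Z. Tang and H. Wang, \emph{The CR Nirenberg problem, Part I: Blow-up analysis and compactness}, arXiv:2610.14797.

\bibitem{Si} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).

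\bibitem{XY} M. Xu and H. Yang, \emph{Isolated singularities of the CR Yamabe equation on the Heisenberg group}, arXiv:2612.23973.

\bibitem{ZKR} R. Zhang, V. Kumar and M. Ruzhansky, \emph{Liouville type theorems for subelliptic systems on the Heisenberg group with general nonlinearity}, arXiv:2303.04210.

\bibitem{Zh} Y.R.-Y. Zhang, \emph{Critical $p$-Laplace equations with monotone coefficients: Liouville classification and a Schoen-type Harnack inequality}, arXiv:2608.09113.

\bibitem{Zhao} B. Zhao, \emph{Liouville type results for semilinear elliptic equation and inequality on Sasakian manifolds}, arXiv:2507.09130.

\end{thebibliography}
\end{document}
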